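\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\fg}{\mathfrak g}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\res}{\llcorner}

\begin{document}

\title[Collapsing instantons and adiabatic calibrated multisections]{Collapsing instantons, adiabatic calibrated multisections\\ and Fukaya's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Hermitian Yang--Mills connections and $G_2$-instantons of arbitrary rank on collapsing torus fibrations, assuming only the natural energy bound. We show that, outside a closed rectifiable subset of codimension two in the base, (i) a subsequence converges on every fiber to a flat connection, (ii) these flat connections form an adiabatic calibrated multisection of the dual fibration, smooth away from a further set of codimension two, (iii) the curvature stays bounded wherever the sheets are distinct. The energy lost in the limit is quantized.

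For Calabi--Yau manifolds this proves, in every dimension, the convergence to a Lagrangian multisection conjectured by Fukaya, over the region where the metric is asymptotically semi-flat. For $G_2$-manifolds it shows that $G_2$-instantons converge to multivalued Fueter sections.
\end{abstract}
\maketitle

\section{Introduction}

Mirror symmetry should turn connections on a torus fibration into submanifolds of the dual fibration. For torus-invariant connections on a line bundle over a flat product, this is achieved by the real Fourier--Mukai transform. Kawai and Pacini \cite{KP} identify the submanifolds which correspond in this way to $G_2$-instantons: they are the \emph{adiabatic calibrated} sections, i.e.\ the solutions of the Fueter equation.

A general instanton is neither abelian nor flat on the fibers, so it has no such transform. One expects the correspondence to reappear as the fibers collapse. For Calabi--Yau manifolds this is a conjecture of Fukaya \cite[Conjecture 5.5]{Fuk}, see also \cite{DJZ}. Roughly, it says that away from a set of codimension two in the base the curvature remains bounded, the connections become flat on the fibers, and the limit defines a Lagrangian multisection of the mirror. To our knowledge it has been established only in complex dimension two. Our goal is to prove such a statement in all dimensions, by a method which applies equally to $G_2$-manifolds.

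Part 1 (Sections \ref{s:set}--\ref{s:quant}) treats a general instanton equation. Part 2 (Sections \ref{s:CY}--\ref{s:G2}) specializes to the two geometries.

\subsubsection*{Note} Section \ref{s:quant}, marked ($\star$), is needed only for the finer description of the bubbling set.

\subsection*{Summary of Part 1} Two notions are involved.

\subsubsection*{Collapsing sequence} The fibers are tori of size $\e_k\to0$ over an $m$-dimensional base. On the universal cover the geometry converges to a translation-invariant one. The base may be curved and the shape of the fibers may vary.

\subsubsection*{Multisection} A flat $U(N)$-connection on a torus is, up to gauge, an unordered $N$-tuple of points in the dual torus. A family of them is thus a multivalued map in the sense of Almgren.

\medskip
The main result is Theorem \ref{main}. For any sequence of instantons with bounded normalized energy it provides the following.

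(i) A closed $(m-2)$-rectifiable set $S$ in the base, outside which the fiberwise connections converge locally uniformly to a H\"older continuous multisection $u$ (Section \ref{s:conv}).

(ii) The adiabatic calibrated equation for $u$, and its smoothness outside a set of dimension at most $m-2$ (Sections \ref{s:conv}, \ref{s:branch}).

(iii) An energy identity, with a quantized defect on $S$ (Sections \ref{s:conv}, \ref{s:quant}).

(iv) Bounds on the curvature and all its derivatives where $u$ has $N$ distinct sheets (Section \ref{s:curv}).

\medskip
The obstacle is that the usual $\e$-regularity theorem applies only at the scale of the fibers. At larger scales the Bochner formula is supercritical, and the moduli space of flat connections is singular where sheets meet. We bypass both problems. A formula expressing the Chern--Simons invariant through one holonomy (Lemma \ref{CS}) shows that small-energy instantons are approximated, with no loss of energy, by Dirichlet-minimizing multivalued maps (Proposition \ref{lin}). They therefore inherit Almgren's energy decay.

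\subsection*{Summary of Part 2}
For Hermitian Yang--Mills connections the energy bound is topological. The limit is a Lagrangian multisection solving the adiabatic special Lagrangian equation, and $S$ has rational tangent planes almost everywhere (Theorem \ref{CY}). This applies to the generic region of the Fermat degeneration in any dimension. For $G_2$-instantons the limit is a multivalued Fueter section (Theorem \ref{G2}). Thus the correspondence of \cite[Theorem 8.4]{KP} holds asymptotically, from connections to submanifolds, in every rank and without symmetry.

\subsection*{Additional comments}
We do not study neighbourhoods of singular fibers, nor the converse problem of constructing instantons from multisections. Statements (i)--(iii) need no non-degeneracy assumption. The curvature bound (iv) is proved only where the limit has multiplicity one.

\subsection*{Comparisons with the literature}\

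1. In real dimension four, adiabatic limits of instantons were studied by Dostoglou--Salamon \cite{DS}. Fukaya's conjecture was addressed for K\"ahler tori by Nishinou \cite{Nis}, and for elliptic K3 surfaces by Datar--Jacob--Zhang \cite{DJZ}, under non-degeneracy assumptions on the spectral covers. In those settings the base is a Riemann surface and the limit is holomorphic. We use no holomorphic structure.

2. Chen \cite{Chen} studied instantons on products of Calabi--Yau surfaces. Haydys \cite{Hay} and Li \cite{Li19} derived Fueter equations as formal limits of gauge-theoretic ones. The torus-invariant reductions of our equations are of generalized Seiberg--Witten type. Multivalued limits for equations of that type go back to Taubes \cite{Tau} and Haydys--Walpuski \cite{HW}.

3. The outline of Section \ref{s:conv} follows Lin \cite{Lin} and Tian \cite{Tian}. Controlling a Chern--Weil form through generic loops is modelled on the Jacobian estimates of Jerrard--Soner \cite{JS}. Lemma \ref{min} adapts an argument of Spadaro \cite{Spa}. Section \ref{s:curv} uses the familiar fact that off-diagonal fields are massive, cf.\ \cite{DS,Moc}.

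\subsection*{Outlook} In the $G_2$ case $S$ is almost everywhere tangent to the gradient lines of Donaldson--Scaduto \cite{DSc}. It would be interesting to know whether $S$ is always a graph, and whether (iv) has an analogue for sheets with multiplicity.

\part{General theory}

\section{Collapsing sequences and their instantons}\label{s:set}

Fix $m,r\ge2$, $n=m+r$, $N\geq 1$ and an open ball $B\subset\R^m$. Set $M_\e=B\times(\R^r/\e\Z^r)$, with a fixed orientation and coordinates $(x^i,y^a)$. We identify each fiber with $T=\R^r/\Z^r$ via $t=y/\e$, and write $\fint$ for the average in $y$. Let $V$ be the vertical distribution. Given a metric, set $H=V^\perp$. Forms then have a bidegree with respect to $H\oplus V$, and a $2$-form splits as $\beta_{HH}+\beta_{HV}+\beta_{VV}$.

\begin{definition}
A \textbf{collapsing sequence} consists of numbers $\e_k\to0$, and of metrics $g_k$ and closed $(n-4)$-forms $\Omega_k$ on $M_k=M_{\e_k}$, such that:
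\begin{enumerate}
\item[(C1)] The lifts to $B\times\R^r$ converge in $C^\infty_{loc}$ to a pair $(g,\Omega)$, necessarily independent of $y$, and $g=g_B(x)+g_T(x)$ has no mixed terms.
\item[(C2)] $-\beta\wedge\beta\wedge\Omega_k\le|\beta|^2\vol$ for every real $2$-form $\beta$.
\item[(C3)] Locally uniformly, $\Omega_k$ differs by $O(\e_k^2)$ from the sum of its components of bidegrees $(m-2,r-2)$ and $(m,r-4)$.
\end{enumerate}
\end{definition}

Equality holds in (C2) exactly on $\fg_k=\{\beta:*\beta=-\beta\wedge\Omega_k\}$. Define $\fg$ in the same way from $(g,\Omega)$. An \textbf{instanton} is a smooth unitary connection $A_k$, on a rank $N$ bundle $E_k\to M_k$, whose curvature $F$ lies in $\fg_k\otimes\mathfrak u(E_k)$. Since $d\Omega_k=0$, it is Yang--Mills. Its normalized curvature and energy density are
\[
G=-\sqrt{-1}\,\e_kF,\qquad e_k(x)=\fint|G|^2\sqrt{\det g_k}\,dy .
\]
The form $G$ is Hermitian, and
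\begin{equation}\label{CW}
|G|^2\vol=-\tr(G\wedge G)\wedge\Omega_k .
\end{equation}

A point $u$ of the dual torus $T^*=\R^r/2\pi\Z^r$ defines the flat connection $d+\sqrt{-1}\sum u_a\,dt^a$. Let $\cA_N(T^*)$ be the space of unordered $N$-tuples in $T^*$. By taking direct sums, it parametrizes the flat $U(N)$-connections on $T$ modulo gauge. For a map $u:B\to T^*$, the same formula is the real Fourier--Mukai transform of \cite[Section 6]{KP}, and its normalized curvature is
\[
\beta_u=\sum_a du_a\wedge dy^a .
\]

\begin{definition}
A $W^{1,2}$ map $u$ with values in $\cA_N(T^*)$ or $\cA_Q(\R^r)$, with sheets $u_j$, is \textbf{adiabatic calibrated} if $\beta_{u_j}\in\fg$ almost everywhere, for all $j$. We set $|du|^2=\sum_j|\beta_{u_j}|^2\sqrt{\det g}$. A point is \textbf{regular} if, near it, $u$ is a sum of smooth sheets, any two of which are disjoint or equal.
\end{definition}

\begin{theorem}\label{main}
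Let $A_k$ be instantons over a collapsing sequence, with $\sup_k\int_Be_k<\infty$. After passing to a subsequence, there are a closed set $S\subset B$ and a map $u\in W^{1,2}_{loc}(B,\cA_N(T^*))$ with the following properties.
\begin{enumerate}
\item[(i)] $S$ is $(m-2)$-rectifiable, with locally finite $\cH^{m-2}$-measure, and $u$ is locally H\"older on $B\setminus S$. If $x_k\to x\notin S$, the restrictions of $A_k$ to the fibers over $x_k$ converge smoothly, modulo gauge, to the flat connection $u(x)$.
\item[(ii)] $u$ is adiabatic calibrated. Its non-regular points in $B\setminus S$ form a set of Hausdorff dimension at most $m-2$.
\item[(iii)] $e_k\,dx\rightharpoonup|du|^2dx+\Theta\,\cH^{m-2}\res S$, where $\Theta$ is locally bounded away from $0$ on $S$ and $\cH^{m-2}$ refers to $g_B$. For $\cH^{m-2}$-a.e.\ $x\in S$ there is a form $c=\sum_{a<b}c_{ab}\,dy^a\wedge dy^b\ne0$, with $c_{ab}\in\Z$, such that
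\[
\Theta(x)=4\pi^2\sqrt{\det g_T}\;*(\nu\wedge c\wedge\Omega),
\]
where $\nu$ is a unit conormal $2$-form of $S$ at $x$.
\item[(iv)] Over compact subsets of $\{x\notin S: u(x)\text{ has $N$ distinct points}\}$ and for large $k$,
\[
|F_{HH}|+|F_{VV}|\le C,\qquad \e_k|\nabla^jF|\le C_j\quad(j\ge0).
\]
\end{enumerate}
\end{theorem}

Norms are taken with respect to $g_k$. In particular, (iv) bounds $F$ in the metric $g_k|_H+\e_k^{-2}g_k|_V$, whose fibers have unit size.

Below we often omit the index $k$. Constants are independent of $k$ and uniform over compact subsets of $B$.

\section{Energy estimates}

Let $\Omega'_k$ be the component of $\Omega_k$ of bidegree $(m,r-4)$; it is zero if $r<4$.

\begin{lemma}
For $\beta\in\fg_k$ and tangent vectors $v,w$,
\begin{align}
2\langle\iota_v\beta,\iota_w\beta\rangle\vol&=-w^\flat\wedge\iota_v(\beta\wedge\beta)\wedge\Omega_k,\label{alg1}\\
(|\beta_{VV}|^2-|\beta_{HH}|^2)\vol&=-\beta_{VV}\wedge\beta_{VV}\wedge\Omega_k'+O(\e^2)|\beta|^2\vol.\label{alg2}
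\end{align}
The same holds for $\beta\in\fg$, without error term.
\end{lemma}
\begin{proof}
For any $2$-form $\alpha$ we have $\alpha\wedge\beta\wedge\Omega_k=-\langle\alpha,\beta\rangle\vol$. The choice $\alpha=w^\flat\wedge\iota_v\beta$ gives \eqref{alg1}. For $\alpha=\beta_{VV}-\beta_{HH}$, the $(2,2)$-part of $\alpha\wedge\beta$ vanishes, so (C3) gives \eqref{alg2}.
\end{proof}

The integral of $\tr F\wedge F$ over a coordinate $4$-torus in a fiber lies in $4\pi^2\Z$ and does not depend on the position of that torus. Averaging over positions shows that it is $O(\e^2)$. Hence
\begin{equation}\label{chern}
\text{for large $k$, the purely vertical components of $\textstyle\fint\tr G\wedge G$ vanish.}
\end{equation}

Set $\theta_k(x,s)=s^{2-m}\int_{B_s(x)}e_k$.

\begin{lemma}\label{mono}
Fix $x_0$. Let $\rho$ be the distance from $x_0$ in the constant metric on $\R^m$ induced by $g_k|_H$ at $(x_0,0)$. Then $e^{Cs}s^{2-m}\int_{\{\rho<s\}}e_k$ is non-decreasing for $\e\le s\le s_0$. In particular $\theta_k(x,s)\le C\theta_k(x,s')$ for $\e\le s\le s'\le s_0$.
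\end{lemma}
\begin{proof}
A Yang--Mills connection satisfies
\[
\int|G|^2\operatorname{div}X-2\sum_{\mu,\lambda}\langle\nabla_\mu X,\partial_\lambda\rangle\langle\iota_\mu G,\iota_\lambda G\rangle=0
\]
for compactly supported $X$, the sum being over an orthonormal frame. Let $Y$ be the horizontal lift of $x-x_0$. Take $X=\psi(\rho/s)Y$, with $\psi$ a non-increasing cutoff. Periodic functions with bounded derivatives oscillate by $O(\e)$ along the fibers. So on $\{\rho\le s\}$ we have $\nabla Y=\mathrm{pr}_H+O(s)$ and $Y^\flat=\rho(d\rho+O(s))$.

Put $I(s)=\e^{-r}s^{2-m}\int\psi(\rho/s)|G|^2\vol$ and $\mathbf n=Y/|Y|$. The identity becomes
\[
sI'=2\e^{-r}s^{2-m}\int\Big(\psi\,(|G_{VV}|^2-|G_{HH}|^2)-\frac\rho s\psi'\,|\iota_{\mathbf n}G|^2\Big)\vol+O(s)\big(sI'+(m-1)I\big).
\]
The second term of the integrand is non-negative. For the first we use \eqref{alg2}. Up to $O(\e)$, the form $\Omega'_k$ is $dx^1\wedge\dots\wedge dx^m$ times a form in $dy$ whose coefficients depend only on $x$. By \eqref{chern} the first term therefore contributes $O(\e)I$. Thus $I'\ge-CI$. Now let $\psi$ tend to the indicator function of $[0,1)$.
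\end{proof}

At the scale of the fibers we can apply the Uhlenbeck--Nakajima $\e$-regularity theorem \cite[Theorem 2.2.1]{Tian} on $B\times\R^r$. It gives $\theta_*>0$ such that, if $\theta_k(x,\e)\le\theta_*$, then over $B_{\e/2}(x)$
\begin{equation}\label{uhl}
\e^{2j}|\nabla^jG|^2\le C_j\,\e^{-m}\int_{B_\e(x)}e_k\qquad(j\ge0).
\end{equation}

\section{Holonomy and the Chern--Simons invariant}

\subsection{Holonomy}
For $\gamma\in\Z^r$ let $U_\gamma(x,y)\in U(E_{x,y})$ be the inverse of parallel transport along the loop $y+s\e\gamma$, $0\le s\le1$. For the flat connection defined by $u\in T^*$ it equals $e^{\sqrt{-1}\gamma\cdot u}$. The section $U_\gamma$ is parallel along these loops.

We also write $\gamma$ for the vector $\sum\gamma^a\partial_{y^a}$. For a coordinate field $\partial_\mu$, the standard variation formula says that $U_\gamma^{-1}\nabla_\mu U_\gamma$ is the average over the loop of $\sqrt{-1}\,G(\partial_\mu,\gamma)$, transported to the base point. Taking traces and averaging over the fiber,
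\begin{equation}\label{wilson}
\partial_\mu\fint\tr U_\gamma=\sqrt{-1}\fint\tr\big(U_\gamma\,G(\partial_\mu,\gamma)\big).
\end{equation}
The left-hand side is zero when $\partial_\mu$ is vertical.

Let $U=(U_1,\dots,U_r)$ be the holonomies for the standard basis, and $U^\gamma=U_1^{\gamma^1}\cdots U_r^{\gamma^r}$. The holonomy around a contractible loop differs from the identity by at most the integral of $|F|$ over a spanning surface. By Minkowski's inequality, in $L^2(T)$ over each $x$,
\begin{equation}\label{hol}
\|\nabla_xU\|\le C\sqrt e,\qquad\|\nabla_tU\|+\|[U_a,U_b]\|\le C\e\sqrt e,\qquad\|U_\gamma-U^\gamma\|\le C|\gamma|^2\e\sqrt e .
\end{equation}

We view $U$ as a map into the compact metric space $(\mathcal X,d)=U(N)^r/U(N)$, the quotient by simultaneous conjugation. If $\xi$ is a Lipschitz function on $\mathcal X$, then $|\partial_\mu\xi(U)|\le C\operatorname{Lip}(\xi)|\nabla_\mu U|$. By the Hoffman--Wielandt inequality, taking joint eigenvalues identifies the commuting locus $\mathcal C\subset\mathcal X$ with $\cA_N(T^*)$ in a bi-Lipschitz way. By \L ojasiewicz's inequality there is $q_0\ge1$ such that
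\begin{equation}\label{loj}
d(U,\mathcal C)^{q_0}\le C\sum_{a,b}|[U_a,U_b]| .
\end{equation}

\subsection{The Chern--Simons formula}
Define $2$-forms $\sigma^{ab}$ on $B$ by
\[
\sigma^{ab}(\partial_i,\partial_j)=\fint\tr(G\wedge G)(\partial_i,\partial_j,\partial_{y^a},\partial_{y^b}).
\]
They are fiber integrals of closed forms, hence closed, and $|\sigma^{ab}|\le Ce$.

\begin{lemma}\label{CS}
Let $R\subset B$ be a planar rectangle and $a\ne b$. Let $\Gamma\subset\R/2\pi\Z$ have at most $N$ points, at mutual distance at least $6\eta$, where $\eta\leq1$. Assume that over $\partial R$ all eigenvalue angles of $U_a$ are within $\eta$ of $\Gamma$. Let $h$ be a smooth function on the circle, with $h(\vartheta)=\vartheta-z$ whenever $z\in\Gamma$ and $|\vartheta-z|\le\eta$. Set
\[
\alpha=\fint\tr\big(h(U_a)\,G(\cdot,\partial_{y^b})\big),\qquad\ell=\oint_{\partial R}\sup_y|G|,\qquad\kappa=\e\sup_{\partial R\times T}|G| .
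\]
If $\ell$ and $\kappa\ell/\eta^2$ are sufficiently small, then
\[
\operatorname{dist}\Big(\int_R\sigma^{ab}+2\oint_{\partial R}\alpha\,,\ 4\pi^2\Z\Big)\le C\kappa\ell/\eta^2 .
\]
\end{lemma}
\begin{proof}
Fix the coordinates $t^c$ with $c\ne a,b$. The boundary of $R\times S^1_a\times S^1_b$ is $Y=\Sigma\times S^1_a$, where $\Sigma=\partial R\times S^1_b$. Modulo $4\pi^2\Z$, the integral of $\tr F\wedge F$ over this $4$-manifold is the Chern--Simons invariant $CS(A)$ of $A|_Y$.

Let $\Pi_z$ be the spectral projection of $U_a$ near $z\in\Gamma$. Represent each $z$ in $[0,2\pi)$ and set $\Phi=h(U_a)+\sum z\,\Pi_z$. Then $e^{\sqrt{-1}\Phi}=U_a$, and $\Phi$ is parallel along $S^1_a$. Moreover $|\nabla\Phi|+|\nabla\Pi_z|\le C|\nabla U_a|/\eta$ in each direction. So these derivatives are at most $C\sup_y|G|/\eta$ along $\partial R$, and at most $C\kappa/\eta$ along $\partial_{t^b}$.

Set $\mathsf b=\sqrt{-1}\,\Phi\,dt^a$ and $A^0=A-\mathsf b$. Since $\mathsf b\wedge\mathsf b=0=\mathsf b\wedge d_A\mathsf b$, the transgression formula reads
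\[
CS(A)-CS(A^0)=2\int_Y\tr(\mathsf b\wedge F).
\]

The connection $A^0$ has trivial holonomy along $S^1_a$. Trivializing by parallel transport, it becomes a loop $A^0(t^a)$ of connections over $\Sigma$. Let $\bar A$ be the mean of this loop and $\mathsf b'=A^0-\bar A$. The pullback of $\bar A$ to $\Sigma\times D^2$ has $\tr F\wedge F=0$, so $CS(\bar A)=0$. Hence
\[
CS(A^0)=\int_Y\tr(\mathsf b'\wedge dt^a\wedge\partial_{t^a}\mathsf b'),\qquad \partial_{t^a}\mathsf b'=\iota_{\partial_{t^a}}F_{A^0}.
\]
The two components of $\iota_{\partial_{t^a}}F_{A^0}$ are bounded by $C\sup_y|G|/\eta$ and $C\kappa/\eta$. The same holds for $\mathsf b'$, which has zero mean. Thus $CS(A^0)=O(\kappa\ell/\eta^2)$.

It remains to remove the terms $z\Pi_z$ from $\mathsf b$. The Gauss equation for the image of $\Pi_z$ gives
\[
\int_\Sigma\tr(\Pi_zF)\in2\pi\sqrt{-1}\,\Z+O(\kappa\ell/\eta^2).
\]
The left-hand side is $O(\ell)$, so the integer vanishes. Altogether,
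\[
\int_{R\times S^1_a\times S^1_b}\tr F\wedge F\in2\oint_{\partial R}\int_{S^1_a\times S^1_b}\tr\big(h(U_a)G(\cdot,\partial_{y^b})\big)+4\pi^2\Z+O(\kappa\ell/\eta^2).
\]
By continuity the integer is independent of the remaining $t^c$. Averaging over them turns the left-hand side into $-\int_R\sigma^{ab}$.
\end{proof}

\section{Linearization at small energy}

\subsection{Multivalued maps}
We use the following facts from Almgren's theory.

\begin{enumerate}
\item[(Q1)] $\cA_Q(\R^r)$ embeds in a bi-Lipschitz way onto a closed subset of a Euclidean space \cite[Theorem 2.1]{DLS}. So does $\cA_N(T^*)$, since $T^*\subset\R^{2r}$. Sobolev maps can be defined through these embeddings.
\item[(Q2)] $W^{1,2}$ maps are approximately differentiable a.e. Coinciding sheets have equal differentials, and the chain rule holds \cite[Section 2.2]{DLS}.
\item[(Q3)] For $w\in W^{1,2}(\cA_Q(\R^r))$, $d\sum_jw_{j,a}\,dw_{j,b}=\sum_jdw_{j,a}\wedge dw_{j,b}$ as distributions. For Lipschitz $w$ this holds because the graph has no boundary \cite[Theorem 2.1]{DLS2}. The general case follows by Lipschitz approximation \cite[Proposition 2.5]{DLS}.
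\item[(Q4)] A Dirichlet minimizer $v:B_1\to\cA_Q(\R^r)$ is H\"older continuous, and $\int_{B_\tau}|dv|^2\le C\tau^{m-2+2\alpha_0}\int_{B_1}|dv|^2$ for some $\alpha_0(m,Q)>0$ \cite[Theorem 3.9 and its proof]{DLS}. If its sheets sum to zero and $v\not\equiv0$, its zero set has dimension at most $m-2$ \cite[Proposition 3.22]{DLS}.
\end{enumerate}

\begin{lemma}\label{min}
An adiabatic calibrated map $w$ into $\cA_Q(\R^r)$ minimizes $\int|dw|^2$ among the maps which agree with it outside a compact set.
\end{lemma}
\begin{proof}
By (Q3) and $d\Omega=0$, the integral of $-\sum_j\beta_{w_j}\wedge\beta_{w_j}\wedge\Omega$ is the same for all competitors. By (C2) it is a lower bound for their energy, and $w$ attains it.
\end{proof}

If $(g,\Omega)$ is constant, this energy is the Dirichlet energy in suitable linear coordinates, so (Q4) applies.

\subsection{The linearization}

\begin{proposition}\label{lin}
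Let $q=2q_0+5$. Consider a collapsing sequence over a neighbourhood of $\bar B_1$ whose limit has constant coefficients. Let $A_k$ be instantons with
\[
\int_{B_1}e_k\le\delta_k^2,\qquad\delta_k\to0,\qquad\e_k\le\delta_k^{\,q}.
\]
Along a subsequence there are points $p^1_k,\dots,p^J_k\in T^*$ and adiabatic calibrated maps $v^l\in W^{1,2}(B_1,\cA_{N_l}(\R^r))$, with $\sum N_l=N$, such that
\begin{enumerate}
\item[(a)] $\delta_k^{-1}\,d\big(U,\sum_l(p^l_k+\delta_kv^l)\big)\to0$ in $L^2(B_1\times T)$;
\item[(b)] $\delta_k^{-2}e_k\,dx\rightharpoonup\sum_l|dv^l|^2dx$ on $B_1$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the limit map.} By \eqref{hol} and \eqref{loj}, we can choose measurably a commuting tuple $\tilde U$ of unitary endomorphisms of $E$ with $\|U-\tilde U\|_{L^2}=o(\delta)$. Extend the embedding (Q1) of $\mathcal C$ to a Lipschitz map $\xi$ on $\mathcal X$. The Poincar\'e inequality for $\xi(U)$ gives $P_k\in\mathcal C$ such that $d(U,P_k)/\delta$ is bounded in $L^2(B_1\times T)$. By \eqref{hol} it is bounded in $W^{1,2}$, so its square is uniformly integrable.

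After passing to a subsequence, the points of $P_k$ fall into clusters with $N_1,\dots,N_J$ elements. The clusters have diameter $O(\delta)$, and their mutual distances are $\gg\delta$. Choose a point $p^l_k$ in each. Let $\rho_k\to\infty$ slowly. Subtracting the $p_k^l$ and dividing by $\delta$ identifies the $\rho_k\delta$-neighbourhood of $P_k$ in $\mathcal C$ with a large subset of $\prod_l\cA_{N_l}(\R^r)$.

Compose this identification with the embedding (Q1), and extend the result to a $C/\delta$-Lipschitz map $\zeta_k$ on $\mathcal X$. Then $\zeta_k(U)$ is bounded in $W^{1,2}$, and its $t$-derivatives tend to zero. Also $\zeta_k(U)-\zeta_k(\tilde U)\to0$. So a subsequence converges in $L^2$ to a $W^{1,2}$ map $v=(v^l)$ from $B_1$ into $\prod_l\cA_{N_l}(\R^r)$. Uniform integrability gives (a). We regard the $N$ sheets $v_j$ as taking values in the disjoint union $\mathcal Y$ of $J$ copies of $\R^r$.

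\medskip
\emph{Step 2: the equation.} For real $f\in C^\infty_c(\mathcal Y)$, define $f_k$ on $T^*$ by $f_k(p^l_k+\delta w)=f(l,w)$, extended by zero. Consider the $\Lambda^2(\R^n)^*$-valued functions
\[
\mathsf M_k(f)=\delta^{-1}\fint\tr\big(f_k(\tilde U)\,G\big).
\]
They are bounded in $L^2(B_1)$. Along a subsequence they have weak limits $\mathsf M(f)$, with values in $\fg$. For finite sums $\phi(x,w)=\sum\phi_i(x)f_i(w)$, the Cauchy--Schwarz inequality and (a) give
\[
\Big|\int\sum_i\phi_i\,\mathsf M(f_i)\Big|^2\le C\int\sum_j\phi(x,v_j(x))^2 .
\]
By the Riesz theorem, $\mathsf M(f)=\sum_jf(v_j)\beta_j$ for $L^2$ functions $\beta_j$ with values in $\fg$, which agree where the sheets agree.

To identify $\beta_j$, expand $f_k=\sum\hat f_k(\gamma)e^{\sqrt{-1}\gamma\cdot u}$ and set $f_k(U)=\sum\hat f_k(\gamma)U_\gamma$. By scaling, $\sum|\hat f_k(\gamma)||\gamma|^i\le C\delta^{-i}$. So \eqref{hol} gives
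\[
\|f_k(U)-f_k(\tilde U)\|_{L^2}\le C\delta^{-1}\|U-\tilde U\|_{L^2}+C\e\delta^{-1}\to0 .
\]
Multiply \eqref{wilson} by $\hat f_k(\gamma)$, sum over $\gamma$ and pass to the limit. We obtain
\[
\partial_i\sum_jf(v_j)=\sum_{j,a}\partial_af(v_j)\,\beta_j(\partial_i,\partial_{y^a}),\qquad0=\sum_{j,a}\partial_af(v_j)\,\beta_j(\partial_{y^b},\partial_{y^a}).
\]
The gradient of $f$ can be prescribed freely at finitely many points. By (Q2) it follows that $(\beta_j)_{HV}=\beta_{v_j}$ and $(\beta_j)_{VV}=0$ a.e. By \eqref{alg2}, also $(\beta_j)_{HH}=0$. Hence $\beta_{v_j}=\beta_j\in\fg$.

\medskip
\emph{Step 3: the energy.} By \eqref{CW}, (C3) and \eqref{chern}, $e_k$ is a fixed linear combination of the components of the forms $\sigma^{ab}_k$, up to $o(1)e_k$. We claim that
\begin{equation}\label{claim}
\delta^{-2}\sigma^{ab}_k\rightharpoonup-2\sum_jdv_{j,a}\wedge dv_{j,b}.
\end{equation}
The right-hand side is the coefficient of $dy^a\wedge dy^b$ in $\sum\beta_{v_j}\wedge\beta_{v_j}$. Since $\beta_{v_j}\in\fg$, the claim implies (b).

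Group the $a$-th coordinates of the $p_k^l$ into clusters at scale $\delta$, as before. Let $\Gamma_k$ contain one point from each. Let $\eta=\rho_k\delta$, with $\rho_k\to\infty$ slowly. Choose $h_k$ as in Lemma \ref{CS}, uniformly Lipschitz and vanishing on $\Gamma_k$, and let $\alpha_k$ be the corresponding $1$-form.

The function $h_k(U_a)/\delta$ is bounded by $C(1+d(U,P_k)/\delta)$. So its square is uniformly integrable, and $\alpha_k/\delta^2$ is uniformly integrable. In $L^2$, $h_k(U_a)/\delta$ is approximated by functions $f_k(\tilde U)$, where $f(l,w)$ is a truncation of $w_a+c_l$ and the $c_l$ are constants. Step 2 thus gives
\[
\delta^{-2}\alpha_k\rightharpoonup\sum_j(v_{j,a}+c_{l(j)})\,dv_{j,b}.
\]
By (Q3), it suffices to show that $\delta^{-2}(\sigma_k^{ab}+2\,d\alpha_k)\to0$ as distributions.

Fix a cube $K\Subset B_1$ and two coordinate directions. The rectangles $R_z\subset K$ parallel to these directions are parametrized by the positions of their four sides and by the other $m-2$ coordinates. Set
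\[
\mathsf a_k(z)=\delta^{-2}\int_{R_z}\sigma_k^{ab},\qquad\mathsf b_k(z)=2\delta^{-2}\oint_{\partial R_z}\alpha_k .
\]
Since $\sigma_k^{ab}$ is closed, each derivative of $\mathsf a_k$ is an integral of components of $\delta^{-2}\sigma^{ab}_k$ along sides of $R_z$. So $\mathsf a_k$ is bounded in $W^{1,1}$. In particular both $\mathsf a_k$ and $\mathsf b_k$ are uniformly integrable.

Put $\bar e(x)=\e^{-m}\int_{B_{2\e}(x)}e$ and fix a large $\Lambda$. Outside a set of $z$ of measure $O(1/\Lambda)+o(1)$, the sides of $R_z$ are longer than $\e$ and
\[
\int_{R_z}e+\oint_{\partial R_z}\Big(\bar e+\fint d(U,P_k)^2\Big)\le\Lambda\delta^2\min\{1,|\partial R_z|\}.
\]
For $x\in\partial R_z$ we then have $\e^{-m}\int_{B_\e(x)}e\le\e^{-1}\oint\bar e$, so $\theta(x,\e)\le\Lambda\e\delta^2$. Hence \eqref{uhl} applies along $\partial R_z$, and gives
\[
\ell\le C\sqrt\Lambda\,\delta,\qquad\kappa\le C\sqrt{\Lambda\e}\,\delta .
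\]
The oscillation of $U$ on $\partial R_z\times T$ is at most $C(\ell+\kappa)$. So $d(U,P_k)\le C\sqrt\Lambda\,\delta=o(\eta)$ there, and Lemma \ref{CS} applies. Its error term is $O(\Lambda\sqrt\e)=o(\delta^2)$. The two integrals in that lemma tend to zero, so the relevant element of $4\pi^2\Z$ is zero.

Thus $\mathsf a_k+\mathsf b_k\to0$ in measure, and therefore in $L^1$. Differentiating with respect to the position of a corner of $R_z$ proves the required convergence, hence \eqref{claim}.
\end{proof}

\section{Convergence}\label{s:conv}

We now begin the proof of Theorem \ref{main}. Pass to a subsequence with $e_k\,dx\rightharpoonup\mu$. By \eqref{hol}, $\xi(U)$ is locally bounded in $W^{1,2}(B\times T)$ and its $t$-derivatives tend to zero. By \eqref{loj}, $d(U,\mathcal C)\to0$ in $L^2$. So we may assume that $U\to u$ in $L^2_{loc}$, for some $u\in W^{1,2}_{loc}(B,\cA_N(T^*))$.

By Lemma \ref{mono} the $(m-2)$-density $\Theta(x)$ of $\mu$, with respect to $g_B$, exists and is locally bounded. Set $S=\{\Theta>0\}$.

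Dilating $B_s(x)\times\R^r$ by $1/s$ replaces $\e$ by $\e/s$ and leaves $U$ unchanged. It turns $\theta(x,s)$ into the energy over $B_1$. If $s\to0$ and $\e/s\to0$, the dilated data form a collapsing sequence with constant limit.

\subsection{Energy decay}

\begin{lemma}\label{decay}
For each compact $K\subset B$ there are $\tau\in(0,1)$ and $\theta_0,s_0>0$ such that, for $x\in K$ and $s\le s_0$,
\[
(\e_k/s)^{1/q}\le\theta_k(x,s)\le\theta_0\quad\Longrightarrow\quad\theta_k(x,\tau s)\le\tfrac12\theta_k(x,s).
\]
\end{lemma}
\begin{proof}
Choose $\tau$ so that $\tau^{2-m}\int_{B_\tau}|dv|^2\le\frac14\int_{B_1}|dv|^2$ for all minimizers with at most $N$ sheets, for each of the constant metrics $g(x)$, $x\in K$. This is possible by (Q4). If the lemma fails, there are counterexamples with $s\to0$ and $\delta^2:=\theta_k(x,s)\to0$. Their dilates satisfy the hypotheses of Proposition \ref{lin}. By part (b) and Lemma \ref{min}, $\limsup\delta^{-2}\theta_k(x,\tau s)\le\frac14$. This is a contradiction.
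\end{proof}

Suppose that $\theta_k(x,s)\le\theta_0$ for large $k$, with $s\le s_0$ fixed. Lemma \ref{decay} gives
\[
\theta_k(x,\tau s)\le\max\{\tfrac12\theta_k(x,s),\ \tau^{2-m}(\e/s)^{1/q}\}.
\]
We can iterate this down to the scale $\sqrt\e$. Below that scale we use Lemma \ref{mono}. The result is that, for some $\alpha,p>0$,
\begin{equation}\label{morrey}
\theta_k(x,s')\le C(s'^{\,2\alpha}+\e^{2p})\qquad(\e\le s'\le s).
\end{equation}
We may assume $p\le\alpha$.

If $\Theta(x_0)$ is below a fixed small multiple of $\theta_0$, the hypothesis holds for all $x$ near $x_0$, with a common $s$. Then $\Theta=0$ near $x_0$. Hence $S$ is closed and $\Theta$ is locally bounded below on $S$. It follows that $\cH^{m-2}\res S$ is locally comparable to $\mu\res S$, and in particular locally finite.

Near any $x_0\notin S$, \eqref{uhl} and \eqref{morrey} give
\begin{equation}\label{small}
\e^{2+j}|\nabla^jF|\le C_j\e^p .
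\end{equation}
Consider $w_k(x)=\xi(U(x,0))$. By \eqref{uhl}, $|dw_k|^2\le C\bar e$. So $\e|dw_k|\le C\e^p$, and $s'^{\,2-m}\int_{B_{s'}}|dw_k|^2$ satisfies the bound \eqref{morrey}. Summing the Poincar\'e inequality over dyadic scales,
\[
|w_k(x)-w_k(x')|\le C|x-x'|^\alpha+C\e^p|\log\e| .
\]
By \eqref{small}, both the oscillation of $U$ along the fibers and $d(U,\mathcal C)$ tend to zero uniformly. Thus $u$ is $C^{0,\alpha}$ and $U\to u$ uniformly near $x_0$.

Let $x_k\to x\notin S$. By \eqref{small} and Uhlenbeck's compactness theorem, the connections on the fibers over $x_k$ subconverge smoothly, modulo gauge, to a flat connection. Its holonomy is $u(x)$, so the whole sequence converges.

\subsection{The equation and the energy identity}
Let $x\notin S$. Let $s_i\to0$ and $\delta_i\to0$ satisfy $\delta_i^2\ge2s_i^{2-m}\mu(\bar B_{s_i}(x))$ and $\delta_i>0$. Choose $k_i\to\infty$ so fast that the dilates of $A_{k_i}$ by $1/s_i$ satisfy the hypotheses of Proposition \ref{lin}. We can also arrange that their holonomies and energies approximate the dilates of $u$ and $\mu$ up to $o(\delta_i)$ and $o(\delta_i^2)$. We conclude that the dilates of $u$, centred and divided by $\delta_i$, subconverge to an adiabatic calibrated map $v$ for $(g(x),\Omega(x))$. The dilates of $\mu$, divided by $\delta_i^2$, converge to $|dv|^2dx$.

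At Lebesgue-a.e.\ $x$ we may take $\delta_i=Cs_i$. Then $v$ is the differential of $u$ at $x$, up to constants and scaling. So $u$ is adiabatic calibrated, and the absolutely continuous part of $\mu$ is $|du|^2dx$.

Suppose that $\mu$ has a singular part on $B\setminus S$. At almost every point $x$ of that part,
\[
s^{-m}\mu(B_s(x))\to\infty,\qquad\int_{B_s(x)}|du|^2=o\big(\mu(B_s(x))\big).
\]
The first property provides radii $s_i\to0$ with $\mu(\bar B_{s_i})\le C\mu(B_{s_i/2})$. Take $\delta_i^2=2s_i^{2-m}\mu(\bar B_{s_i})$. By the second property $v$ is constant. But the limit of the dilates of $\mu$ is non-zero, a contradiction.

Hence $\mu=|du|^2dx+\mu\res S$. An integrable function has zero $(m-2)$-density $\cH^{m-2}$-a.e. So $\mu\res S$ has positive finite density $\Theta$ almost everywhere. By Preiss's theorem \cite{Pre}, $S$ is rectifiable and $\mu\res S=\Theta\,\cH^{m-2}\res S$. This proves (i) and the first assertions of (ii) and (iii).

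\section{The branch set}\label{s:branch}

Near a point of $B\setminus S$, the map $u$ splits into clusters, each of which lifts to $\R^r$. So the rest of (ii) follows from the next result, which is Almgren's theorem with variable coefficients.

\begin{proposition}
The non-regular set of a H\"older continuous adiabatic calibrated map $w$ into $\cA_Q(\R^r)$ has dimension at most $m-2$.
\end{proposition}
\begin{proof}
We use induction on $Q$, working in a small ball. If $Q=1$ then $w$ minimizes a positive quadratic energy with smooth coefficients, so it is smooth. The equation is linear, so the average of the sheets is a smooth solution. Subtracting it, we may assume that the sheets sum to zero. Away from the zero set $Z$ of $w$, the map splits locally and the inductive hypothesis applies. It remains to show that either $w\equiv0$ or $\dim Z\le m-2$.

Use geodesic balls of $g_B$, with radial coordinate $\rho$. On $\R^r$ use the metric $\sqrt{\det g_T}\,g_T^{-1}$. For a given centre $x$, let $D(s)$ be the energy in $B_s(x)$, and set $\mathsf h(s)=\int_{\partial B_s(x)}|w|^2$. By Lemma \ref{min}, $w$ is stationary for the variations $(1+\lambda\phi(\rho))w$ and for the flow of $\phi(\rho)\rho\,\partial_\rho$. As in \cite[Section 3.1]{DLS}, these give
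\[
D=\int_{\partial B_s}\langle w,\partial_\rho w\rangle,\qquad D'=\frac{m-2}sD+2\int_{\partial B_s}|\partial_\rho w|^2+O(D).
\]
Direct differentiation gives $\mathsf h'=\frac{m-1}s\mathsf h+2D+O(\mathsf h)$. The error terms come from derivatives of the two metrics.

Where $\mathsf h>0$, set $\mathcal I=sD/\mathsf h$. By the Cauchy--Schwarz inequality $e^{Cs}\mathcal I(s)$ is non-decreasing. Moreover
\begin{equation}\label{freq}
s\frac d{ds}\log(s^{1-m}\mathsf h)=2\mathcal I+O(s).
\end{equation}
So $\mathsf h$ is doubling, and cannot vanish at one radius unless it vanishes at all radii up to some locally uniform $s_0$. Therefore either $w\equiv0$, or $\mathsf h>0$ for every centre and small radius.

Assume the latter. If $x\in Z$, H\"older continuity with exponent $\alpha$ and \eqref{freq} force $\mathcal I(0^+)\ge\alpha$. Then $\mathcal I\ge\alpha/2$ on $(0,s_0]$, after decreasing $s_0$. Hence
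\begin{equation}\label{growth}
\fint_{B_s(x)}|w|^2\le C(s/s')^{\alpha}\fint_{B_{s'}(x)}|w|^2\qquad(x\in Z,\ s\le s'\le s_0).
\end{equation}

Suppose $\cH^d(Z)>0$ for some $d>m-2$. Choose $x_0\in Z$ and $s_i\to0$ with $\cH^d_\infty(Z\cap B_{s_i}(x_0))\ge cs_i^d$. Dilate $w$ by $1/s_i$ and normalize in $L^2(B_1)$. Since $\mathcal I$ is bounded at $x_0$, the resulting maps $w^i$ are bounded in $W^{1,2}_{loc}$. They subconverge in $L^2_{loc}$ to a map $v\not\equiv0$ whose sheets sum to zero.

The map $v$ is adiabatic calibrated for the constant structure at $x_0$. Indeed, Step 2 of Proposition \ref{lin} applies to $\mathsf M_i(f)=\sum_jf(w^i_j)\beta_{w^i_j}$, with the chain rule in place of \eqref{wilson}. So $v$ is a continuous Dirichlet minimizer. By \eqref{growth}, it vanishes at every limit of zeros of the $w^i$. Its zero set therefore has positive $\cH^d_\infty$-measure, contradicting (Q4).
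\end{proof}

\section{Curvature bounds}\label{s:curv}

We prove (iv). Let $x_0\notin S$ be a point where $u$ has $N$ distinct values. Since $U\to u$ uniformly, there are $c_a\in\mathbb C$ such that the Hermitian endomorphism
\[
W=\sum_a(c_aU_a+\bar c_aU_a^*)
\]
has $N$ uniformly separated eigenvalues over a fixed neighbourhood of $x_0$. Let $\Pi_1,\dots,\Pi_N$ be its spectral projections. For an $\operatorname{End}E$-valued tensor $X$, write $X^o$ for its off-diagonal part. Then $|X^o|\le C|[W,X]|$. The commutator $[U_a,X]$ measures the change of $X$ under parallel transport around a loop of length $O(\e)$. Therefore
\begin{equation}\label{mass}
\|X^o\|\le C\e(\|\nabla X\|+\|X\|),
\end{equation}
in both the $L^2$ and the sup norm on each fiber. Below, $\|\cdot\|$ is the $L^2(T)$ norm.

Set $F_j=\nabla^jF$. The Yang--Mills equation gives, schematically,
\begin{equation}\label{boch}
\nabla^*\nabla F_j=\sum_{a+b=j}[F_a,F_b]+\sum_{a\le j}\mathsf R_a*F_a ,
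\end{equation}
with bounded tensors $\mathsf R_a$. The trilinear form $\tr(X[Y,Z])$ vanishes when two of its arguments are diagonal.

We show $\e|F_j|\le C_j$ by induction, shrinking the neighbourhood at each step. We also show that $\e^2\int\|F_{j+1}\|^2dx$ is bounded.

For $j=0$, the cubic term in the Bochner formula is at most $C|F||F^o|^2$. By \eqref{mass} and \eqref{small}, its fiber average is $o(1)(\|F_1\|^2+\|F\|^2)$.

For $j\ge1$, each cubic term contains a factor $F_a$ with $a\le j/2$, which is $O(1/\e)$ by induction. The term is thus at most $C\e^{-1}(|F_j^o||F_b|+|F_j||F_b^o|)$, with $b\le j$. By \eqref{mass}, its fiber average is at most $C(\|F_{j+1}\|+\|F_j\|+\e^{-1})(\|F_j\|+\e^{-1})$.

In both cases, setting $f=\e^2|F_j|^2+1$ and $\Delta=\operatorname{div}\operatorname{grad}$, we find
\begin{equation}\label{sub}
\int f\Delta\phi\ge\int\phi\,(\e^2|F_{j+1}|^2-Cf)
\end{equation}
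for compactly supported $\phi=\phi(x)\ge0$. Here integrals are taken against $\e^{-r}\vol$. Since $\int f$ is bounded, \eqref{sub} gives the integral bound on $F_{j+1}$.

Next fix a centre $x$, and let $\rho$ be as in Lemma \ref{mono}. Let $\chi\ge0$ be a cutoff supported in $[0,1)$ and equal to $1$ on $[0,\frac12]$. Set
\[
\chi_s=s^{-m}\chi(\rho/s),\qquad I(s)=\int\chi_sf,\qquad\phi_s(\rho)=\int_\rho^\infty\rho'\chi_s(\rho')\,d\rho'.
\]
For $s\ge\e$ we have $\Delta\phi_s=s\,\partial_s\chi_s+O(s^{1-m})$ on $\{\rho<s\}$. So \eqref{sub} yields $I'(s)\ge-CI(2s)$. Integrating over $[\e,s_0]$, with $s_0$ small and fixed, we get $\sup_{[\e,s_0]}I\le C\sup_{[s_0,2s_0]}I\le C$.

The average of $f$ over $B_\e(x)\times T$ is therefore bounded. For $j=0$, \eqref{uhl} converts this into a pointwise bound. For $j\ge1$, \eqref{boch} gives $\Delta|F_j|\ge-C\e^{-1}|F_j|-C\e^{-2}$, and the mean value inequality at scale $\e$ does the same. This completes the induction.

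Finally, \eqref{mass} gives $|F^o|\le C$. Also $|\nabla\Pi_l|\le C|\nabla U|\le C$. So the function $\tr(\Pi_lF(\partial_{y^a},\partial_{y^b}))$ has gradient $O(1/\e)$, and oscillation $O(1)$ on each fiber. By the Gauss equation, its integral over a coordinate $2$-torus lies in $2\pi\sqrt{-1}\,\Z+O(\e^2)$. That integral is $O(\e)$, so the integer is zero and the mean is $O(1)$. Thus $|F_{VV}|\le C$, and \eqref{alg2} gives $|F_{HH}|\le C$. \qed

\section{($\star$) The bubbling set}\label{s:quant}

We complete the proof of (iii). At $\cH^{m-2}$-a.e.\ $x\in S$, the dilates of $\mu$ converge to $\Theta(x)\cH^{m-2}\res L$, where $L=T_xS$. A diagonal sequence of dilates of the $A_k$ then has constant limit structure and satisfies $e_k\,dx\rightharpoonup\Theta(x)\cH^{m-2}\res L$.

The forms $\sigma_k^{ab}$ subconverge to closed $(m-2)$-currents of locally finite mass supported in $L$. By the constancy theorem, these are constant multiples of $L$:
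\begin{equation}\label{limit}
\sigma^{ab}_k\rightharpoonup-4\pi^2c_{ab}\,\nu\;\cH^{m-2}\res L,\qquad c_{ab}\in\R .
\end{equation}
Together with \eqref{CW}, (C3) and \eqref{chern}, this gives the formula for $\Theta(x)$. In particular $c\neq0$.

Consider the rectangles $R_z$ normal to $L$ which meet $L$ in their interior. As in Step 3 of Proposition \ref{lin}, the functions $z\mapsto\int_{R_z}\sigma_k^{ab}$ are locally bounded in $W^{1,1}$. So they converge in $L^1_{loc}$ to $-4\pi^2c_{ab}$, for the appropriate orientation. Also $\oint_{\partial R_z}\bar e\to0$ in $L^1_{loc}$. Fix $z$ for which both limits hold pointwise along a subsequence. By \eqref{uhl}, $\ell$ and $\kappa$ tend to zero, so $U$ subconverges uniformly to a constant on $\partial R_z\times T$. Lemma \ref{CS}, with fixed $\Gamma$ and $\eta$, shows that $c_{ab}\in\Z$. This proves Theorem \ref{main}. \qed

\medskip
We record one further fact. Take $v=w=\tau\in L$ in \eqref{alg1}. Since $\iota_\tau\nu=0$, \eqref{limit} implies that along this sequence
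\begin{equation}\label{tang}
\iota_\tau G\to0\quad\text{in }L^2_{loc}\qquad(\tau\in L).
\end{equation}

\part{Applications to special holonomy}

\section{The Calabi--Yau case: Fukaya's conjecture}\label{s:CY}

Let $r=m$. A \textbf{semi-flat} K\"ahler metric, in the complex coordinates $x+\sqrt{-1}y$, has the form $\sum\phi_{ij}(dx^idx^j+dy^idy^j)$, where $(\phi_{ij})>0$ is the Hessian of a function on $B$. The mirror fibration $B\times T^*$ carries the symplectic form $\sum dx^a\wedge du_a$.

\begin{theorem}\label{CY}
Let $(X_k,\omega_k)$ be compact K\"ahler manifolds of complex dimension $m\geq2$, with $[\omega_k]=\e_k\lambda_k$ and $\e_k\to0$. Assume that $X_k$ contains $M_{\e_k}$ as an open subset, that $\omega_k$ is exact on the fibers, and that the lifted K\"ahler structures converge in $C^\infty_{loc}$ to a semi-flat one. Let $A_k$ be Hermitian Yang--Mills connections on bundles $E_k\to X_k$ of rank $N$ and degree zero, with $-ch_2(E_k)\cdot\lambda_k^{m-2}$ bounded above.

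Then the conclusions of Theorem \ref{main} hold. The regular part of $u$ is a Lagrangian multisection, whose sheets are locally of the form
\[
u_j=df_j,\qquad\sum\phi^{ab}\,\partial_a\partial_bf_j=0 .
\]
For $\cH^{m-2}$-a.e.\ $x\in S$, the plane $T_xS\subset\R^m$ is spanned by integer vectors.
\end{theorem}
\begin{proof}
Take $\Omega_k=\omega_k^{m-2}/(m-2)!$. The Hodge--Riemann relations give (C2), with $\fg_k$ the space of primitive $(1,1)$-forms. The restriction of $\omega_k$ to a fiber is $\e_k$-periodic, has zero mean, and has bounded derivatives of all orders. So it is $O(\e_k^j)$ for every $j$. Hence $V$ and $H$ are Lagrangian up to $O(\e_k^2)$, which gives (C3). By Chern--Weil theory,
\[
\int_Be_k\le\e_k^{2-m}\int_{X_k}\tr F\wedge F\wedge\Omega_k=-\frac{8\pi^2}{(m-2)!}\,ch_2(E_k)\cdot\lambda_k^{m-2}.
\]
So Theorem \ref{main} applies.

The form $\beta_u$ has type $(1,1)$ if and only if $\partial_iu_a$ is symmetric. It is primitive if and only if $\sum\phi^{ia}\partial_iu_a=0$. This gives the description of the sheets.

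Finally, consider the sequence of Section \ref{s:quant}. A primitive $(1,1)$-form annihilated by $L$ is also annihilated by $JL$. It is therefore a form on the $4$-plane $(L\oplus JL)^\perp$. By \eqref{tang}, the limit of $\tr G\wedge G$ is a multiple of the volume form of that plane. So the kernel of $c$ in $V$ is $JL$. Since $c$ is integral, $JL$ is rational, and hence so is $L$.
\end{proof}

The equation for $f_j$ is the adiabatic limit of the special Lagrangian equation in the mirror, in the sense of \cite[Section 5]{KP}.

The geometric hypotheses of Theorem \ref{CY} describe the expected behaviour of Calabi--Yau metrics near a large complex structure limit. They were proved by Li \cite[Section 5]{Li22} for the Fermat family
\[
X_s=\Big\{Z_0\cdots Z_{m+1}+e^{-s}\sum Z_i^{m+2}=0\Big\}\subset\mathbb{CP}^{m+1}.
\]
Along a subsequence $s\to\infty$, and over an open subset of full measure of the base, the rescaled Ricci-flat metrics converge smoothly to a semi-flat metric in the coordinates $s^{-1}\log z_i$. Here $\e=2\pi/s$, and $\lambda_k$ is a fixed multiple of the hyperplane class. The Donaldson--Uhlenbeck--Yau theorem then gives the following.

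\begin{corollary}
Along such a subsequence, let $E_s\to X_s$ be polystable bundles of degree zero, with fixed rank and bounded $ch_2(E_s)\cdot c_1(\mathcal O(1))^{m-2}$. Then their Hermitian Yang--Mills connections satisfy the conclusions of Theorem \ref{CY} over this open set.
\end{corollary}

\section{The $G_2$ case: Fueter multisections}\label{s:G2}

Let $m=3$ and $r=4$. Suitable limit structures include the semi-flat $G_2$-manifolds of \cite{Bar}, and in particular the flat model of \cite{KP}.

\begin{theorem}\label{G2}
Let $\varphi_k$ be closed $G_2$-structures on $M_{\e_k}$ which are exact on the fibers. Assume that their lifts converge in $C^\infty_{loc}$ to a $G_2$-structure $\varphi$ whose metric has no mixed terms. Let $A_k$ be $G_2$-instantons of rank $N$ with
\[
\sup_k\ \e_k^{-2}\int_{M_k}|F|^2\vol<\infty .
\]
Then the conclusions of Theorem \ref{main} hold, and the sheets of $u$ solve the Fueter equation. At $\cH^1$-a.e.\ $x\in S$, the line $T_xS$ is spanned by the metric dual of the covector $v\mapsto\int_Tc\wedge\iota_v\varphi$.
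\end{theorem}
\begin{proof}
Take $\Omega_k=\varphi_k$. The operator $\beta\mapsto-*(\varphi_k\wedge\beta)$ has eigenvalues $1$ on $\Lambda^2_{14}$ and $-2$ on $\Lambda^2_7$. This gives (C2), with $\fg_k=\Lambda^2_{14}$. As in Theorem \ref{CY}, $\varphi_k|_V=O(\e_k^2)$. So $V$ is within $O(\e_k^2)$ of a coassociative plane, and (C3) follows from \cite[Lemma 7.4]{KP}. Hence Theorem \ref{main} applies.

Identify $V^*$ with $V$ using $g_T$. By \cite[Corollary 7.10]{KP}, the condition $\beta_{u_j}\in\Lambda^2_{14}$ says that the graph of $u_j$ is adiabatic calibrated in their sense, i.e.\ that $u_j$ is a Fueter section.

For the last claim, use \eqref{alg1} with $w=\tau\in L$ and with $v$ horizontal and normal to $L$. By \eqref{tang} and \eqref{limit}, $\tau^\flat\wedge\iota_v\nu\wedge c\wedge\varphi=0$. This says that $\int_Tc\wedge\iota_v\varphi=0$. For $v=\tau$ the same integral is a non-zero multiple of $\Theta(x)$.
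\end{proof}

\end{document}
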